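\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\DeclareMathOperator{\cyc}{cyc}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bd}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\SST}{{\mathcal T}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tW}{\widetilde W}

\begin{document}
\title[A cubulation criterion and random simplicial trees]{A cubulation criterion for 2-complexes, with applications to random simplicial spanning trees}
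\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{05E45, 05C05, 20F65, 20F67, 60C05}

\begin{abstract}
The simplicial matrix-tree theorem weights each two-dimensional spanning tree by the squared order of its first homology group. Kahle and Newman conjectured that the fundamental group of a random tree with these weights has Kazhdan's property (T). We disprove the conjecture. With probability $1-O(1/n)$, the group is infinite and acts properly and cocompactly on a $\CAT(0)$ cube complex. It is therefore linear and residually finite, and the tree, although rationally acyclic, has finite covers with arbitrarily large first Betti number. The result holds for spanning trees of the simplex and of complete colorful complexes with equal color classes. It follows from a deterministic criterion that cubulates 2-complexes whose links have maximum average degree bounded below four and whose short link cycles are well separated.
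\end{abstract}

\keywords{matrix-tree theorem, determinantal hypertree, complete colorful complex, property (T), cube complex}
\maketitle

\section{Introduction}

Cayley's formula counts the spanning trees of a complete graph, and Kalai~\cite{Kalai} found its analogue for simplicial complexes. Let $\Delta$ be a connected 2-dimensional simplicial complex with $H_1(\Delta;\Qq)=0$. A \emph{spanning tree} of $\Delta$ is a subcomplex $\Upsilon$ that contains every edge and satisfies $H_1(\Upsilon;\Qq)=H_2(\Upsilon;\Qq)=0$. Write $\SST_2(\Delta)$ for the set of these trees. The quantity computed by the matrix-tree theorem is
\[\tau_2(\Delta)=\sum_{\Upsilon\in\SST_2(\Delta)}\abs{H_1(\Upsilon;\Zz)}^2.\]
Kalai evaluated it for the simplex and Adin~\cite{Adin} for complete colorful complexes. Aalipour, Duval, Kook, Lee and Martin~\cite{ADKLM} refined Adin's formula by means of weighted Laplacian spectra.

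A tree of dimension two need not be contractible, so these formulas invite the question of what spaces they are counting. To make it precise, call $\Upsilon$ a \emph{random spanning tree} of $\Delta$ if it is drawn with probability
\begin{equation}\label{eq:measure}
\abs{H_1(\Upsilon;\Zz)}^2/\tau_2(\Delta).
\end{equation}
This measure was introduced by Lyons~\cite{Lyons09}. When $\Delta$ is the 2-skeleton of a simplex, $\Upsilon$ is known as the \emph{determinantal hypertree}. Kahle and Newman~\cite{KN} proved that it is aspherical with high probability, so that its homotopy type is determined by $\pi_1(\Upsilon)$, and that this group is infinite and hyperbolic.

Kahle and Newman also made two conjectures~\cite[\S6]{KN}. One predicts Cohen--Lenstra statistics for $H_1(\Upsilon;\Zz)$. It was disproved at the prime~2 by M\'esz\'aros~\cite{Meszaros}, and a recent preprint~\cite{CL} proves it at odd primes. The other states that $\pi_1(\Upsilon)$ has Kazhdan's property~(T) with high probability. In support of it, the Linial--Meshulam process acquires property~(T) as soon as every edge lies in a triangle~\cite{HKP}, and Vander Werf~\cite{VW} proved property~(T) for the union of a slowly growing number of independent hypertrees. We show that the conjecture is false, and that with high probability no nontrivial subgroup of $\pi_1(\Upsilon)$ has property~(T).

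The proof rests on a deterministic theorem. Let $\Sigma$ be a finite 2-dimensional simplicial complex. The \emph{link} of a vertex $v$ is the graph with one vertex for each edge containing $v$ and one edge for each triangle containing $v$. A \emph{wheel} is a set of triangles that forms a cycle in some link. For a set $Y$ of triangles, let $\Theta(Y)$ be the bipartite graph that joins each triangle of $Y$ to its three edges. We call $Y$ \emph{strongly connected} if $\Theta(Y)$ is connected, and we write $\cyc(Y)$ for the cycle rank (first Betti number) of $\Theta(Y)$. A wheel has cycle rank~1.

\begin{theorem}\label{thm:criterion}
For every $\varepsilon>0$ there is an integer $L$ with the following property. Let $\Sigma$ be a finite, connected, pure 2-dimensional simplicial complex such that
\begin{enumerate}
\item[(A)] every subgraph of every link has average degree at most $4-\varepsilon$;
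\item[(B)] $\cyc(Y)\leq2$ for every strongly connected set $Y$ of at most $L$ triangles that contains a wheel.
\end{enumerate}
Then $\pi_1(\Sigma)$ is a torsion-free hyperbolic group that acts properly and cocompactly on a $\CAT(0)$ cube complex.
\end{theorem}

Condition (B) is vacuous if all links have girth greater than $L$. The theorem is thus a counterpart to \.Zuk's criterion~\cite{Zuk}, which deduces property~(T) from good expansion of the links. The closest earlier result that we know is Ashcroft's link condition for cubulating polygonal complexes~\cite{Ashcroft}. It requires families of cutsets in the links, each with its points at angular distance at least $\pi$, together with a solution of gluing equations. Our hypotheses involve only counting, and we solve the relevant gluing equations in the course of the proof.

Theorem~\ref{thm:criterion} is proved in Section~\ref{section:proof}. Following Sageev~\cite{Sageev} and Bergeron and Wise~\cite{BW}, we construct enough walls in the universal cover. The walls are neighborhoods of tracks in the sense of Dunwoody~\cite{Dunwoody}; for walls in other random groups, see~\cite{OW,MP}. A track that crosses an edge must continue into every triangle on that edge, where it turns around one of the two endpoints. The wall is convex if it never turns around the same vertex too many times in succession. When the two turns are used equally often, the turns around a vertex behave like a percolation of density $1/2$ on its link. Condition (A) allows us to correlate the turns so that all components are trees of bounded depth.

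Section~\ref{section:ccc} applies the criterion to \emph{complete colorful complexes}. For $r\geq3$ and $m\geq1$, take $n=rm$ vertices divided into $r$ color classes of size $m$. Let $\Delta(r,m)$ consist of all sets of at most three vertices with distinct colors. Thus $\Delta(n,1)$ is the 2-skeleton of the simplex, which is the case of the conjecture.

\begin{theorem}\label{thm:trees}
Let $\Upsilon$ be a random spanning tree of $\Delta(r,m)$, and let $n=rm$. With probability $1-O(1/n)$, the group $G=\pi_1(\Upsilon)$ is infinite, torsion-free and hyperbolic, and acts properly and cocompactly on a $\CAT(0)$ cube complex. In that event:
\begin{enumerate}
\item no nontrivial subgroup of $G$ has property~{\rm(T)};
\item $G$ embeds in $GL_k(\Zz)$ for some $k$, and so is residually finite;
\item a subgroup of finite index in $G$ maps onto a nonabelian free group, so $\Upsilon$ has finite covers with arbitrarily large first Betti number.
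\end{enumerate}
\end{theorem}

The implied constant is absolute. Part (3) says that a typical simplicial tree behaves like a hyperbolic rational homology 3-sphere~\cite{Agol}. Part (2) is not a formal consequence of hyperbolicity, according to the recent preprint~\cite{LM}.

\section{Preliminaries}\label{sec-prelim}

We write $f_i$ for the number of $i$-dimensional faces of a complex, $\bd_i$ for its real boundary maps, and $\bd_i^*$ for their transposes. For symmetric matrices, $K\preceq K'$ means that $K'-K$ is positive semidefinite.

A random subset $F$ of a finite set is \emph{determinantal} with kernel $K$, where $0\preceq K\preceq I$, if $\Pp(S\subseteq F)$ is the principal minor of $K$ indexed by $S$, for every~$S$. The complement of $F$ then has kernel $I-K$, and Hadamard's inequality gives
\begin{equation}\label{eq:hadamard}
\Pp(S\subseteq F)\leq\prod_{s\in S}\Pp(s\in F).
\end{equation}
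If $K\preceq K'$, then the corresponding random sets can be coupled so that $F\subseteq F'$; see \cite{BBL} and \cite[Theorem~2.9]{Lyons14}. The set of triangles of the random tree~\eqref{eq:measure} is determinantal, and its kernel is the orthogonal projection onto $(\ker\bd_2)^\perp$~\cite{Lyons09}. In the same way, the projection onto $(\ker\bd_1)^\perp$ is the kernel of the uniform spanning tree of a connected graph.

We next recall the geometry that we need, all of which can be found in~\cite{BH}. In a 2-complex made of hyperbolic triangles, the link of a point is a metric graph whose edge lengths are angles. A geodesic through the point arrives and departs in directions at distance at least $\pi$ in the link. Suppose that the complex is finite and connected and that every embedded cycle in every vertex link has length at least $2\pi$. Then its universal cover is $\CAT(-1)$. Its fundamental group is torsion-free and hyperbolic, and has the same boundary at infinity as the cover. In a $\CAT(-1)$ space, geodesics between points are unique, local geodesics are geodesics, and the distance to a closed convex set is a convex function along geodesics.

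A subgroup $H$ of a hyperbolic group $G$ has \emph{codimension one} if the quotient of a Cayley graph of $G$ by $H$ has more than one end. We denote its limit set by $\bd H\subseteq\bd G$. We use the following form of the Bergeron--Wise criterion.

\begin{theorem}[{\cite[Theorem~1.4]{BW}}]\label{thm:BW}
Let $G$ be a hyperbolic group. Suppose that for any distinct $\xi_+,\xi_-\in\bd G$ there is a quasiconvex subgroup $H$ of codimension one such that $\bd G\sm\bd H$ is the disjoint union of two open $H$-invariant sets, one containing $\xi_+$ and the other $\xi_-$. Then $G$ acts properly and cocompactly on a $\CAT(0)$ cube complex.
\end{theorem}

\begin{theorem}[\cite{NR,HW,Agol}]\label{thm:Agol}
Let $G$ be a hyperbolic group that acts properly and cocompactly on a $\CAT(0)$ cube complex. Then every subgroup of $G$ with property~{\rm(T)} is finite, and $G$ embeds in some $GL_k(\Zz)$. Unless $G$ is virtually cyclic, it has a subgroup of finite index that maps onto a nonabelian free group.
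\end{theorem}

\section{Proof of the main criterion}\label{section:proof}

Fix an integer $q\geq\max(4,16/\varepsilon)$ and put
\[M=7q,\qquad R=4M+8,\qquad L=7R.\]
Throughout this section $\Sigma$ satisfies the hypotheses of Theorem~\ref{thm:criterion} with this value of~$L$. By (A), a set $U$ of vertices of a link spans at most $(2-8/q)\abs{U}$ edges.

\subsection{A negatively curved model}
We begin by isolating the short wheels. For a set $D$ of triangles, let $\hat D$ be obtained from disjoint copies of these triangles by gluing them along their common edges, with no further identification of vertices. It is a simplicial complex with connected links, and the map $\hat D\to\Sigma$ is injective on edges.

\begin{lemma}\label{lem:clusters}
There is a family of strongly connected sets of triangles, called \emph{clusters}, no two of which share an edge, with the following properties.
\begin{enumerate}
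\item $\hat D$ is simply connected for every cluster $D$.
\item Call a triangle \emph{ordinary} if it lies in no cluster. Let $\Lambda_v$ be the spanning subgraph of the link of $v$ whose edges are the ordinary triangles. Call a vertex of $\Lambda_v$ a \emph{sink} if it is an edge of a cluster. Then $\Lambda_v$ has no cycle of length at most $R$, and no path of length at most $R$ between distinct sinks.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a strongly connected set of at most $L$ triangles containing two distinct wheels. Then $\cyc(Y)=2$ by (B). The \emph{core} of $\Theta(Y)$ is what remains after repeatedly deleting vertices of degree one. Let $Y^\circ$ be the set of triangles in the core. It is strongly connected and contains every wheel of $Y$. A connected graph has the same core as any connected subgraph of the same cycle rank. Hence
\begin{equation}\label{eq:core}
(Y')^\circ=Y^\circ\quad\text{whenever $Y'\supseteq Y$ is strongly connected and $\abs{Y'}\leq L$.}
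\end{equation}
In particular $(Y^\circ)^\circ=Y^\circ$. Define the \emph{double clusters} to be the sets $Y^\circ$ with $\abs{Y}\leq3R$. Define the \emph{single clusters} to be the wheels with at most $R$ triangles that are contained in no double cluster.

We claim that if $D,D'$ are clusters and $Y=D\cup P\cup D'$ is strongly connected for a set $P$ of at most $R$ triangles, then $D=D'$. Note that $\abs{Y}\leq L$. Suppose that $D$ is double, so that $Y^\circ=D$ by~\eqref{eq:core}. Then $D'$ cannot be single, since it would lie in $D$, and therefore $D'=Y^\circ=D$. If instead $D$ and $D'$ were distinct single clusters, then $Y^\circ$ would be a double cluster containing them. This proves the claim. The case $P=\emptyset$ shows that distinct clusters share no edge.

For (1), embed $\Theta(D)$ in $\hat D$ using barycenters. Since links are connected, every loop in $\hat D$ can be pushed off the vertices and into $\Theta(D)$. Each wheel gives a cycle of $\Theta(D)$ that is null-homotopic in $\hat D$. If $D$ is single, this cycle generates $\pi_1(\Theta(D))$. If $D$ is double, the core is a theta graph, a figure eight, or two cycles joined by a path. In each case any two distinct cycles normally generate the fundamental group.

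For (2), every wheel with at most $R$ triangles lies in a cluster, which excludes short cycles. Suppose that $P$ is a path of length at most $R$ in $\Lambda_v$ between distinct sinks. By the claim, both sinks are edges of one cluster $D$. Then $\cyc(D\cup P)>\cyc(D)$, so $D$ is single by (B). The triangles of the wheel $D$ that contain $v$ form a connected subgraph of the link of $v$, and this subgraph contains both ends of $P$. Hence $D\cup P$ contains a second wheel. But then $D$ lies in the double cluster $(D\cup P)^\circ$, a contradiction.
\end{proof}

\begin{definition}\label{defn:Z}
A \emph{block} is a cluster or a single ordinary triangle. For a block $B$, let $\Gamma_B$ be the 1-skeleton of $\hat B$, a connected simple graph. Let $Z$ be obtained from the 1-skeleton of $\Sigma$ by attaching the cone over $\Gamma_B$ for every block~$B$.

The vertices and edges of $\Sigma$ are the \emph{base} vertices and edges of $Z$. The other edges are \emph{radial}, and the triangles of the cones are \emph{pages}. Give every page the metric of the hyperbolic triangle with angle $2\pi/3$ at the cone point and angles $\pi/R$ at the base vertices.
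\end{definition}

A base edge lies in exactly one page for each block containing it.

\begin{lemma}\label{lem:Z}
We have $\pi_1(Z)\cong\pi_1(\Sigma)$, and the universal cover $\tZ$ is $\CAT(-1)$.
\end{lemma}

\begin{proof}
As $\hat B$ is simply connected, attaching its triangles kills the same loops as coning off $\Gamma_B$. This proves the first assertion.

The link of a cone point is the simple graph $\Gamma_B$ with edges of length $2\pi/3$. The link of a base vertex $v$ has edges of length $\pi/R$. It is obtained by subdividing every edge of $\Lambda_v$ once and adding vertices for the radial edges of clusters. Each sink is joined to exactly one added vertex, and there are no other new edges. An embedded cycle therefore contains the subdivision of a cycle of $\Lambda_v$ or of a path between distinct sinks. By Lemma~\ref{lem:clusters} it has more than $2R$ edges. Thus all cycles in vertex links have length at least $2\pi$.
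\end{proof}

\subsection{Turning rules}
The next lemma is a fractional orientation of the graphs $\Lambda_v$. It is the only place where (A) is used.

\begin{lemma}\label{lem:orient}
There are rational numbers $\omega(v,e,t)\geq0$, indexed by the flags $v\in e\subset t$ with $t$ ordinary, such that:
\begin{enumerate}
\item $\omega(v,e,t)+\omega(v,e',t)=1/2$, where $e,e'$ are the two edges of $t$ at $v$;
\item $\sum_t\omega(v,e,t)\leq1-2/q$, and the sum is zero if $e$ is an edge of a cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $v$ and let $S$ be the set of sinks of $\Lambda_v$. Each edge of $\Lambda_v$ must divide a mass of $1/2$ between its ends, where sinks have capacity 0 and other vertices have capacity $1-2/q$. By the max-flow min-cut theorem, a rational solution exists provided that
\begin{equation}\label{eq:hall}
\tfrac12\abs{E(U)}\leq(1-2/q)\abs{U\sm S}
\end{equation}
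for every vertex set $U$, where $E(U)$ is the set of edges that it spans. We may assume that $U$ induces a connected subgraph.

If $\abs{U}\leq R$, this subgraph is a tree with at most one sink, so $\abs{E(U)}\leq\abs{U\sm S}$. This gives~\eqref{eq:hall} because $q\geq4$. If $\abs{U}>R$, the balls of radius $R/2$ around the sinks of the subgraph are disjoint, and each has at least $R/2$ vertices. Hence $\abs{U\sm S}\geq(1-2/R)\abs{U}\geq(1-2/q)\abs{U}$. Now~\eqref{eq:hall} follows from $\frac12\abs{E(U)}\leq(1-4/q)\abs{U}$.
\end{proof}

Fix an edge $e=ab$, and let $T$ be the set of ordinary triangles containing it. A \emph{label} is a pair $(v,\In)$ or $(v,\Out)$ with $v\in\{a,b\}$. For $t\in T$, define a probability distribution on the four labels by
\[\mu_t(v,\Out)=\omega(v,e,t),\qquad\mu_t(v,\In)=\tfrac12-\omega(v,e,t).\]

\begin{definition}\label{defn:state}
A \emph{state} of $e$ assigns a label to each $t\in T$, using each of $(a,\Out)$ and $(b,\Out)$ at most once. We say that $t$ \emph{turns around} $v$ if its label has first entry~$v$. A state is a \emph{root at $v$} if it does not use $(v,\Out)$. It is a \emph{leaf at $v$} if it uses $(v,\Out)$ but not $(v,\In)$. Otherwise it is \emph{inner at $v$}.
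\end{definition}

\begin{lemma}\label{lem:states}
There is a random state $s$ of $e$, with rational probabilities, such that for all $t\in T$ and $v\in\{a,b\}$:
\begin{enumerate}
\item $s(t)$ has distribution $\mu_t$;
\item $\Pp\big(s(t)=(v,\Out)\text{ and $s$ is a leaf at $v$}\big)\geq\mu_t(v,\Out)/M$;
\item $\Pp\big(s(t)=(v,\In)\text{ and $s$ is a root at $v$}\big)\geq\mu_t(v,\In)/M$;
\item with positive probability, $t$ is the only triangle that turns around $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $T\neq\emptyset$. Call a label $\ell$ \emph{heavy} for $t$ if $\mu_t(\ell)\geq1/q$. Let $\ell_v(t)$ be $(v,\In)$ if that label is heavy for $t$, and $(v,\Out)$ otherwise. Since $q\geq4$, the label $\ell_v(t)$ is always heavy. Choose $t_v\in T$ maximizing $\mu_t(v,\Out)$. By Lemma~\ref{lem:orient}(2), every $t\neq t_v$ has $\mu_t(v,\Out)\leq1/2-1/q$, and hence $\ell_v(t)=(v,\In)$.

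Let $[v;t,\ell]$ be the assignment that gives $t$ the label $\ell$ and every other $t'$ the label $\ell_v(t')$. Define a measure $\nu$ by adding the following masses, for both orderings $(v,u)$ of the ends of $e$:
\[
\begin{array}{lll}
\mu_t(v,\Out)/M & \text{on }[u;t,(v,\Out)] & \text{for each }t\in T,\\[2pt]
1/M & \text{on }[v;t_v,\ell_u(t_v)], &\\[2pt]
\mu_{t_v}(v,\In)/M & \text{on }[v;t_v,(v,\In)], &\\[2pt]
1/(M\abs{T}) & \text{on }[u;t,\ell_v(t)] & \text{for each }t\in T.
\end{array}
\]
All these assignments are states. Any distribution that is pointwise at least $\nu$ satisfies (2) by the first line, (3) by the next two, and (4) by the last.

The total mass $\abs{\nu}$ is at most $7/M=1/q$. Let $\nu_t$ be the marginal of $\nu$ at $t$. If $\ell$ is heavy for $t$, then $\nu_t(\ell)\leq\abs{\nu}\leq\mu_t(\ell)$. If not, then $t$ can receive $\ell$ only as the distinguished triangle in the first or third line, so $\nu_t(\ell)\leq\mu_t(\ell)/M$. Therefore
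\[\mu'_t=\frac{\mu_t-\nu_t}{1-\abs{\nu}}\]
is a probability distribution on labels, and $\sum_t\mu'_t(v,\Out)\leq1$ for each $v$.

The numbers $\mu'_t(v,\Out)$ thus form a fractional matching between $T$ and $\{a,b\}$. By the integrality of the bipartite matching polytope, they are the marginals of a random matching with rational probabilities. Label $t$ by $(v,\Out)$ if it is matched to $v$. If it is unmatched, label it $(a,\In)$ or $(b,\In)$ with probabilities proportional to their values under $\mu'_t$. This defines a distribution $\nu'$ on states with marginals $\mu'_t$. The distribution $\nu+(1-\abs{\nu})\nu'$ has all four properties.
\end{proof}

\subsection{Walls}
A \emph{cut} of a block $B$ is an unordered partition of the vertices of $\Gamma_B$ into two nonempty parts. An edge is \emph{crossing} if its ends lie in different parts. A \emph{tile} over $B$ is a copy of the cone over $\Gamma_B$ together with a cut. A \emph{node} over a base edge $e$ is a copy of~$e$.

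\begin{proposition}\label{prop:W}
There is a finite complex $W$, obtained from disjoint tiles and nodes by identifying each crossing edge of each tile with a node over the same edge, such that:
\begin{enumerate}
\item[(W1)] each node over $e$ lies in exactly one tile over each block containing $e$;
\item[(W2)] the link of every base vertex of $W$ has diameter less than $\pi$;
\item[(W3)] every cut of every block occurs on some tile;
\item[(W4)] if $e=ab$ lies in distinct blocks $B$ and $B'$, and $g,g'\neq e$ are edges of $\Gamma_B,\Gamma_{B'}$ that meet $e$ at $a,b$ respectively, then there is a node over $e$ in whose tiles neither $g$ nor $g'$ is crossing.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Nodes and tiles.} For each edge $e$ we define a random \emph{marking}. First choose a state as in Lemma~\ref{lem:states}. Then give each end $v$ of $e$ a \emph{level}. The level is 0 if the state is a root at $v$, is $M$ if it is a leaf at $v$, and is uniform in $\{1,\dots,M-1\}$ if it is inner at $v$. Finally, if $e$ is an edge of a cluster, choose independently and uniformly a cut of that cluster for which $e$ is crossing.

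Let $N$ be a sufficiently divisible positive integer. Take $N$ nodes over each edge, and mark them in exactly the proportions just described. If $\Gamma_B$ has $k$ vertices, take $2^{2-k}N$ tiles for every cut of $B$. This gives (W3). Each edge of $\Gamma_B$ is crossing for $2^{k-2}$ cuts, hence in exactly $N$ tiles over~$B$.

{\bf Gluing.} Let $e$ be an edge of a cluster $B$. For each cut in which $e$ is crossing, there are as many tiles with this cut as nodes over $e$ marked by it. Attach them by any bijection.

Now let $t$ be an ordinary triangle, let $v$ be one of its vertices, and let $e,e'$ be its edges at $v$. There are $N/2$ tiles over $t$ whose cut separates $v$ from the other two vertices. Their crossing edges are $e$ and $e'$. There are also $N/2$ nodes over each of $e,e'$ at which $t$ turns around $v$. We will pair these nodes and attach one tile to each pair.

Let $\mathcal A$ be the set of nodes over $e$ at which $t$ has label $(v,\Out)$, and $\mathcal A'$ the set of nodes over $e'$ at which it has label $(v,\In)$. Both have size $N\omega(v,e,t)$ by Lemma~\ref{lem:orient}(1). Suppose that they are nonempty, and consider levels at $v$. The set $\mathcal A$ has no roots, and a fraction at least $1/M$ of it consists of leaves. The set $\mathcal A'$ has no leaves, and a fraction at least $1/M$ of it consists of roots. Consequently, for $1\leq j\leq M$, the fraction of $\mathcal A$ with level at most $j$ is at most $j/M$, whereas the fraction of $\mathcal A'$ with level at most $j-1$ is at least
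\[\frac1M+\Big(1-\frac1M\Big)\frac{j-1}{M-1}=\frac jM.\]
Sort both sets by level and pair them in order. Each node of $\mathcal A$ then has a partner of strictly smaller level at $v$, which we call its \emph{parent at $v$}. Repeat with $e$ and $e'$ exchanged. Doing this for all $t$ and $v$ completes the construction, and (W1) holds.

{\bf Links.} Let $\bar v$ be a base vertex of $W$ over $v$. Its link is connected, because vertices are identified only as a result of gluing edges. It is a union of stars, one for each radial edge at $\bar v$, and distinct stars meet only at nodes. If it contains no node, it is a single star of diameter at most $2\pi/R$. Otherwise each of its points is within $2\pi/R$ of a node.

Every node at $\bar v$ that is not a root at $v$ has a unique parent at $v$, at distance at most $2\pi/R$ in the link. Following parents leads to a root in at most $M$ steps. If this root lies in a tile over a cluster, that tile is unique, and we define the \emph{anchor} of the original node to be the radial edge of the tile adjacent to the root in the link. Otherwise the anchor is the root itself.

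Two nodes in the same star have the same anchor. Indeed, if the star belongs to a tile over an ordinary triangle, one node is the parent of the other. If it belongs to a tile over a cluster, both nodes are roots by Lemma~\ref{lem:orient}(2), and their anchor is the center of the star. By connectedness, all nodes at $\bar v$ have a common anchor. Every point of the link is within $(2M+3)\pi/R$ of it. Since $4M+6<R$, this proves (W2).

{\bf Property (W4).} If $B$ is an ordinary triangle, then $g$ is noncrossing exactly when $B$ turns around $b$. If both blocks are ordinary triangles, take a state in which only $B$ turns around $b$, as provided by Lemma~\ref{lem:states}(4). Then $B'$ turns around $a$, so $g'$ is noncrossing too. Otherwise exactly one block is a cluster, say $B'$. Take the same state together with the cut of $B'$ that separates $a$ from all other vertices. This combination occurs because the cut was chosen independently of the state.
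\end{proof}

The complex $W$ has a natural map to $Z$. A \emph{wall} is the universal cover $\tW$ of a component of $W$, together with a lift $\tW\to\tZ$ of this map. We use the words cone, tile, node and base for the lifted objects as well. Let $O(\tW)\subseteq\tZ$ be the union of all base vertices, all base edges that are not images of nodes, and all cones that are not images of tiles.

\begin{lemma}\label{lem:convex}
Every wall embeds isometrically in $\tZ$, and no geodesic in a wall has a base vertex in its interior. There is a locally constant function $\chi\colon O(\tW)\to\{\pm1\}$, unique up to sign, that takes different values at the two ends of every node.
\end{lemma}

\begin{proof}
By (W2), a geodesic of $\tW$ cannot pass through a base vertex. Away from base vertices, the map $\tW\to\tZ$ is locally an isometric embedding. This is clear off the base edges. At an interior point of a node it follows from (W1). At an interior point of a noncrossing edge, the map is the inclusion of one page into a union of pages glued along a common geodesic side. Thus geodesics of $\tW$ map to local geodesics of $\tZ$, which are geodesics.

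Regard $\tW$ as a convex subcomplex of $\tZ$. By (W1), a cone containing a node is a tile, and the nodes in a tile are exactly its crossing edges. Hence every closed path in the base of a cone uses an even number of nodes. Since $\tZ$ is simply connected, the same holds for every closed path of base edges. We can therefore give signs to the base vertices, uniquely up to a global change, so that the sign changes exactly across nodes. The sign is constant on each edge and cone of $O(\tW)$.
\end{proof}

By (W3), every cone of $\tZ$ is a tile of some wall, so the cones are embedded. On each tile of $\tW$, the function $\chi$ induces the cut of that tile.

\begin{lemma}\label{lem:separate}
For every geodesic line $\gamma$ in $\tZ$ there is a wall $\tW$ such that $\gamma\cap\tW$ is a compact segment and $\chi$ takes opposite values on the two components of $\gamma\sm\tW$.
\end{lemma}

\begin{proof}
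Base edges are geodesics, and a line that runs along part of a base edge contains all of it. Let $(p_i)_{i\in\Zz}$ be the successive points at which $\gamma$ meets a base vertex or crosses a base edge transversally. They form a discrete sequence, unbounded in both directions, because $\tZ$ is locally finite and its cones are bounded. Let $\sigma_i$ be $p_i$ itself if it is a vertex, and otherwise the closed base edge containing it. In the latter case $\gamma$ passes to a different page of $\sigma_i$ at $p_i$. Since $\Sigma$ is pure, each segment $[p_{i-1},p_i]$ lies in some cone $C_i$. Neither of $\sigma_{i-1},\sigma_i$ contains the other, by uniqueness of geodesics.

It suffices to find $j<k$ and a wall containing $[p_j,p_k]$ for which $\sigma_j$ and $\sigma_k$ are not nodes and have opposite signs. Indeed, $\gamma$ must then leave the wall at $p_k$. This follows from Lemma~\ref{lem:convex} if $\sigma_k$ is a vertex, and from the fact that a noncrossing edge lies in only one page of the wall otherwise. The same holds at $p_j$. By convexity $\gamma\cap\tW=[p_j,p_k]$, and the remaining rays have the signs of $\sigma_j$ and $\sigma_k$.

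Suppose first that $\sigma_{i-1}$ and $\sigma_i$ are disjoint for some $i$. Choose a cut of $C_i$ with $\sigma_{i-1}$ in one part and $\sigma_i$ in the other. By (W3) some wall contains $C_i$ with this cut, and we take $(j,k)=(i-1,i)$.

Otherwise every $\sigma_i$ is an edge, and $\sigma_{i-1}\cap\sigma_i$ is a single vertex $v_i$. The $v_i$ are not all equal, since $\gamma$ is unbounded. Choose $i$ with $v_i\neq v_{i+1}$. These are the two ends of $\sigma_i$, and the cones $C_i,C_{i+1}$ lie over distinct blocks. By (W4) there is a wall in which $\sigma_i$ is a node while $\sigma_{i-1}$ and $\sigma_{i+1}$ are noncrossing. These two edges have the signs of $v_i$ and $v_{i+1}$, which are opposite. Take $(j,k)=(i-1,i+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemma~\ref{lem:Z}, the group $G=\pi_1(\Sigma)$ is torsion-free and hyperbolic, with $\bd G=\bd\tZ$. If $G$ is trivial there is nothing more to prove. Otherwise let $\xi_+,\xi_-\in\bd G$ be distinct, let $\gamma$ be the line joining them, and take $\tW$ as in Lemma~\ref{lem:separate}. The fundamental group of the corresponding component of $W$ embeds in $G$ and acts cocompactly on the convex set $\tW$. It has a subgroup $H$ of index at most two that preserves $\chi$. Thus $H$ is quasiconvex and $\bd H=\bd\tW$.

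The distance to $\tW$ is a convex function on $\gamma$ that vanishes exactly on a compact segment, so it tends to infinity at both ends. Therefore $\xi_\pm\notin\bd H$. Moreover, the two rays of $\gamma$ have opposite signs and give distinct ends of $H\backslash\tZ$. Hence $H$ has codimension one.

Every $\xi\in\bd G\sm\bd H$ has a neighborhood in $\tZ\cup\bd\tZ$ that misses $\tW$ and on whose intersection with $\tZ$ the function $\chi$ is constant. For if points $x_i,y_i$ of opposite signs both converged to $\xi$, then the segments $[x_i,y_i]$ would contain points of $\tW$, and by hyperbolicity these would converge to $\xi$ as well. So $\chi$ divides $\bd G\sm\bd H$ into two open $H$-invariant sets that separate $\xi_+$ from $\xi_-$. Theorem~\ref{thm:BW} now applies.
\end{proof}

\begin{example}
If every edge of $\Sigma$ lies in at most three triangles, then (A) holds with $\varepsilon=1$, and we may take $L=3192$. So $\pi_1(\Sigma)$ is cubulated whenever the links have girth greater than $3192$; we have not tried to optimize this number. Some condition of this kind is necessary. Finite simplicial quotients of the building of $PGL_3(\Qq_2)$ by torsion-free lattices have 3-regular links of girth~6, and their fundamental groups have property~(T).
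\end{example}

\begin{remark}
The number 4 is the limit of this construction. Suppose that every edge lies in at least four triangles, all ordinary. Join two ends of nodes when a tile turns from one to the other. The resulting finite graph has average degree at least two, so it cannot be a forest. We do not know whether Theorem~\ref{thm:criterion} itself remains true for 4-regular links of large girth.
\end{remark}

\section{Complete colorful complexes}\label{section:ccc}

In this section $\Delta=\Delta(r,m)$, $n=rm$, and $\Upsilon$ is a random spanning tree of $\Delta$. We assume that $n$ is large. All implied constants are independent of $r$ and $m$. Each edge of $\Delta$ lies in
\[d=(r-2)m\geq n/3\]
triangles, so $f_2(\Delta)=df_1(\Delta)/3$. Every spanning tree has $h=f_1(\Delta)-n+1$ triangles. By symmetry, each triangle belongs to $\Upsilon$ with probability $h/f_2(\Delta)\leq3/d$. Hence~\eqref{eq:hadamard} gives
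\begin{equation}\label{eq:spread}
\Pp(S\subseteq\Upsilon)\leq(9/n)^{\abs{S}}
\end{equation}
for every set $S$ of triangles.

Identify the link of $v$ in $\Delta$ with the graph $\Lambda$ induced on the neighbors of $v$. It is connected and $d$-regular. Let $\Omega$ be the random spanning subgraph of $\Lambda$ that contains each edge independently with probability $1/d$. For the simplex, Vander Werf~\cite{VW} showed that a link of $\Upsilon$ is distributed as the union of a uniform spanning tree and an independent binomial random graph. The following is a one-sided version for colorful complexes.

\begin{lemma}\label{lem:link}
The link of $v$ in $\Upsilon$ can be coupled with $\Omega$ so that it is contained in the union of $\Omega$ and a spanning tree of $\Lambda$.
\end{lemma}

\begin{proof}
For a real 1-chain $x$ of $\Lambda$, let $v*x$ be its cone with apex $v$. Let $K$ be the kernel of $\Upsilon$. The link is determinantal, and its kernel $K_v$ satisfies $\langle x,K_vx\rangle=\langle v*x,K(v*x)\rangle$. Let $\Pi$ be the kernel of the uniform spanning tree of $\Lambda$. We claim that
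\begin{equation}\label{eq:kernel}
I-K_v\succeq(1-1/d)(I-\Pi).
\end{equation}

Given $x$, put $y=(I-\Pi)x$. This is a cycle, and we may assume that it is nonzero. Deleting $v$ from $\Delta$ leaves the 2-skeleton of a complete colorful complex on $n-1$ vertices. By~\cite[Lemma~4.2]{ADKLM}, with all weights equal to 1, each eigenvalue of its total Laplacian $\mathcal L=\bd_2\bd_2^*+\bd_1^*\bd_1$ is the number of vertices outside some set of at most two color classes. Thus $\mathcal L\succeq(d-1)I$. The operator $\mathcal L$ preserves the space of cycles and agrees there with $\bd_2\bd_2^*$. So $c=\bd_2^*\mathcal L^{-1}y$ is a 2-chain avoiding $v$ with
\[\bd_2c=y,\qquad\norm{c}^2=\langle y,\mathcal L^{-1}y\rangle\leq\frac{\norm{y}^2}{d-1}.\]
Then $z=v*y-c$ is a 2-cycle of $\Delta$. As $I-K$ is the projection onto the 2-cycles,
\[\langle x,(I-K_v)x\rangle\geq\frac{\langle v*x,z\rangle^2}{\norm{z}^2}=\frac{\norm{y}^4}{\norm{y}^2+\norm{c}^2}\geq\Big(1-\frac1d\Big)\norm{y}^2.\]
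This proves~\eqref{eq:kernel}. The right side of~\eqref{eq:kernel} is the kernel of the complement of the union of $\Omega$ and an independent uniform spanning tree. The lemma follows by comparison of kernels.
\end{proof}

The spanning tree contributes less than 2 to the average degree of any subgraph. The percolation $\Omega$ is critical, and we now show that this leaves room below 4.

\begin{lemma}\label{lem:A}
There is an absolute constant $\varepsilon>0$ such that $\Upsilon$ satisfies {\rm(A)} with probability $1-O(1/n)$.
\end{lemma}

\begin{proof}
It suffices to show that a fixed link fails (A) with probability $O(n^{-2})$. Put $\alpha=1/(27\ee^7)$.

{\bf Small sets.} A nonempty set of $k$ vertices can span $3k/2$ or more edges only if $k\geq4$. Let $4\leq k\leq\alpha n$ and $j=\lceil3k/2\rceil$. By~\eqref{eq:spread}, the probability that the link contains such a set is at most
\[\binom nk\binom{\binom k2}{j}\Big(\frac9n\Big)^j
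\leq\Big(\frac{\ee n}k\Big)^k\Big(\frac{3\ee k}n\Big)^{3k/2}
=\Big(\frac{27\ee^5k}n\Big)^{k/2}
\leq\Big(\frac{27\ee^5k}n\Big)^2\ee^{4-k}.\]
The sum over $k$ is $O(n^{-2})$. Outside this event, all subgraphs on at most $\alpha n$ vertices have average degree less than 3.

{\bf Large sets.} The size of the component of a vertex in $\Omega$ is dominated by the total size of a branching process with offspring distribution $\mathrm{Bin}(d,1/d)$. As $d\to\infty$, this process converges to the critical Poisson branching process, which is almost surely finite. So there is an absolute constant $s$ such that, for large $n$, a given vertex lies in a component of size greater than $s$ with probability at most $\alpha/4$. Let $F_1$ be the number of such vertices. Then $\Ee F_1\leq\alpha n/4$.

Let $F_2$ be the cycle rank of $\Omega$, which is at most the number of edges lying on cycles. Consider an edge $xy$ of $\Lambda$ and a fixed integer $j$. If the component of $x$ in $\Omega-y$ has at most $j$ vertices, then the conditional probability that an edge other than $xy$ joins it to $y$ is at most $j/d$. Letting $d$ and then $j$ tend to infinity shows that $xy$ lies on a cycle of $\Omega$ with probability $o(1/d)$. Since $\Lambda$ has at most $nd/2$ edges, $\Ee F_2=o(n)$.

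Changing one edge changes each $F_i$ by at most $2s$, and the expected number of edges of $\Omega$ is at most $n/2$. The Bernstein form of the bounded differences inequality for Bernoulli variables~\cite[Corollary~1.4]{Warnke} gives
\[\Pp(F_i\geq\Ee F_i+\lambda)\leq\exp\Big(-\frac{\lambda^2}{4s^2n+4s\lambda/3}\Big).\]
Hence, except with probability exponentially small in $n$, we have $F_1\leq\alpha n/2$ and $F_2\leq\alpha n/(4s)$.

Assume these bounds, and let $U$ be any set of at least $\alpha n$ vertices of $\Lambda$. At least $\alpha n/2$ of them lie in components of size at most $s$. The subgraph of $\Omega$ induced on $U$ therefore has at least $\alpha n/(2s)$ components, and its cycle rank is at most $F_2$. Its number of edges is at most
\[\abs{U}-\frac{\alpha n}{2s}+\frac{\alpha n}{4s}\leq\Big(1-\frac\alpha{4s}\Big)\abs{U}.\]
A spanning tree adds fewer than $\abs{U}$ edges. By Lemma~\ref{lem:link}, we may take $\varepsilon=\alpha/(2s)$.
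\end{proof}

\begin{lemma}\label{lem:B}
For every fixed $L$, the tree $\Upsilon$ satisfies {\rm(B)} with probability $1-O(1/n)$.
\end{lemma}

\begin{proof}
Let $Y$ be a strongly connected set of triangles of $\Upsilon$, and let $f_0,f_1,f_2$ be the face numbers of the complex that it generates. Then $\cyc(Y)=2f_2-f_1+1$. This complex is connected and has no nonzero 2-cycles, so $f_0-f_1+f_2\leq1$. Consequently
\[f_0\leq f_2+2-\cyc(Y).\]
If (B) fails, then $\Upsilon$ therefore contains $j\leq L$ triangles on at most $j-1$ vertices. For each $j$ there are $O(n^{j-1})$ such sets in $\Delta$, and~\eqref{eq:spread} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Every spanning tree of $\Delta$ is connected. It is also pure: each edge lies on a cycle of the graph, so an edge in no triangle would give a nonzero class in $H^1(\Upsilon;\Qq)$. Take $\varepsilon$ from Lemma~\ref{lem:A} and the corresponding $L$ from Theorem~\ref{thm:criterion}. By Lemmas~\ref{lem:A} and~\ref{lem:B}, with probability $1-O(1/n)$ the group $G$ is torsion-free and hyperbolic and acts properly and cocompactly on a $\CAT(0)$ cube complex.

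To see that $G$ is nontrivial, we use the counting argument of \cite{Kalai} and \cite[\S4]{KN}. Adin's formula \cite{Adin}, which is the unweighted case of \cite[Theorem~1.2]{ADKLM}, gives
\[\tau_2(\Delta)=n^{\binom{r-2}2}\,(n-m)^{r(r-3)(m-1)}\,(n-2m)^{\binom r2(m-1)^2}.\]
Each base is at least $d$, and the exponents add up to $f_1(\Delta)-2n+3\geq h-n$. The number of trees is at most
\[\binom{f_2(\Delta)}h\leq\Big(\frac{\ee d}3\Big)^h\Big(\frac{f_1(\Delta)}h\Big)^h\leq\Big(\frac{\ee d}3\Big)^h\ee^n.\]
A tree with trivial first homology has probability $1/\tau_2(\Delta)$, so
\[\Pp\big(H_1(\Upsilon;\Zz)=0\big)\leq(\ee/3)^h(\ee d)^n.\]
Since $h\geq n^2/3-n$, this is $O(1/n)$.

Thus, with probability $1-O(1/n)$, the group $G$ is also nontrivial, and hence infinite. A nontrivial torsion-free virtually cyclic group is isomorphic to $\Zz$, whereas $G$ has finite abelianization. So $G$ is not virtually cyclic, and Theorem~\ref{thm:Agol} gives (1), (2) and the first part of (3). Finally, a nonabelian free group has subgroups of finite index with arbitrarily large rank. Their preimages in $G$ define the required covers of~$\Upsilon$.
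\end{proof}

\begin{remark}
Lemma~\ref{lem:link} depends on the squared torsion weights, and we have not proved the analogue of Theorem~\ref{thm:trees} for the uniform measure on trees. It would also be interesting to treat color classes of unequal sizes, or the vertex weights of \cite[Theorem~1.2]{ADKLM}. There some links can have average degree greater than 4, so the number of nodes in Proposition~\ref{prop:W} would have to vary from edge to edge.
\end{remark}

\end{document}
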